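# Symmetry breaking for O(n+1,1) ↓ O(n,1): all principal series and all irreducible representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge2$ we classify the symmetry breaking operators between arbitrary principal series of $O(n+1,1)$ and $O(n,1)$. We determine which of them are differential, and we find all zeros of the regular symmetry breaking operators. We also determine the branching multiplicity for every pair of irreducible admissible representations. In both settings we compute all higher Ext groups. Every exceptional case comes from two Bernstein–Gelfand–Gelfand (BGG) complexes with interlacing highest weights.

## 1. Introduction

### 1.1 Setting

Fix $n\ge 2$, and put $m=\lfloor n/2\rfloor$ and $\mathbb N=\{0,1,\dots\}$. Admissible representations are taken in their smooth Casselman–Wallach form, and all maps are continuous.

Let $G=O^+(n+1,1)$ be the full conformal group of $S^n=\mathbb R^n\cup\{\infty\}$. The stabilizer of $S^{n-1}=\{x_n=0\}\cup\{\infty\}$ is $G'=H\times\langle r\rangle$, where $H=O^+(n,1)$ and $r$ is the reflection in $S^{n-1}$. A *symmetry breaking operator* (SBO) is a $G'$-map from a representation of $G$ to one of $G'$.

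The stabilizers of $\infty$ are $P=MAN$ and $P'=M'AN'$. Here $M=O(n)$, $M'=O(n-1)\times\langle r\rangle$, $A$ consists of dilations, and $N,N'$ consist of translations. For $V\in\widehat M$, $W\in\widehat{M'}$ and $\lambda,\nu\in\mathbb C$, the principal series are
$$I(V,\lambda)=\operatorname{Ind}_P^G V_\lambda,\qquad J(W,\nu)=\operatorname{Ind}_{P'}^{G'}W_\nu .$$
Induction is unnormalized, so $I(\Lambda^p\mathbb C^n,p)$ is the space of $p$-forms. The duals are $I(V,n-\lambda)$ and $J(W,n-1-\nu)$.

Put $[V:W]=\dim\operatorname{Hom}_{O(n-1)}(V,W)\in\{0,1\}$. Let $\omega_V,\omega_W$ be the scalars by which $-1\in M'$ acts, and define $\kappa\in\{0,1\}$ by $(-1)^\kappa=\omega_V\omega_W$. We call the pair $(I(V,\lambda),J(W,\nu))$ **resonant** if $\nu-\lambda\in\kappa+2\mathbb N$.

We have $O(n+1,1)=G\times\{\pm1\}$, and $O(n,1)$ projects isomorphically onto $G'$. Our branching problem is therefore equivalent to that of [K17, KS15, KS18]. Their pair $(I_\delta(V,\lambda),J_\varepsilon(W,\nu))$ corresponds to the extension of $W$ to $M'$ with $(-1)^\kappa=\delta\varepsilon$.

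### 1.2 Previous results

*Principal series.* For scalar bundles, the differential SBOs were found by Juhl [J] and all SBOs by Kobayashi–Speh [KS15]. For differential forms this was done by Kobayashi–Kubo–Pevzner [KKP] and Kobayashi–Speh [KS18], the latter using the residue formula and the zeros found in [K17].

For general $V,W$, [KS18] proves that the multiplicity is $[V:W]$ for non-resonant pairs, and that all SBOs are differential when $[V:W]=0$. When $[V:W]=1$ it constructs a holomorphic family $\widetilde{\mathbb A}_{\lambda,\nu}$ of regular SBOs and gives a sufficient condition for the multiplicity to exceed one. Differential SBOs for $n=2$ are Rankin–Cohen operators [KP]. Pérez-Valdés [PV] solved part of the resonant case for $n=3$, and records the general problem as open even for $n=3$.

*Irreducible representations.* The multiplicity is at most one [SZ]. It was determined in [KS15, KS18] for constituents of spherical principal series, for trivial infinitesimal characters, and for irreducible principal series. A law for interlacing regular integral infinitesimal characters was conjectured in [KS18], and is stated for special orthogonal groups in [KS19]. Generic $L$-packets are governed by the local Gross–Prasad conjecture; see [Ch]. Kobayashi [K26] proved that multiplicities in coherent families are constant on regions bounded by "fences".

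### 1.3 Results

For a partition $s$ with at most $k/2$ nonzero parts, let $[s]$ be the corresponding representation of $O(k)$ on traceless tensors. Every irreducible representation of $O(k)$ is some $[s]$ or $[s]\det$. These two coincide exactly when $s$ has $k/2$ nonzero parts, and $[s]$ is then called *self-associate*.

Throughout, $F$ and $F'$ denote irreducible finite-dimensional representations of $G$ and $G'$. Equivalently, they are representations of $O(n+2,\mathbb C)$ and $O(n+1,\mathbb C)\times\langle r\rangle$. Write $F'\subset F$ if $F'$ occurs in $F|_{G'}$. In that case put $e=1$ if $F$ or $F'|_H$ is self-associate, and $e=0$ otherwise.

The BGG complex of $F$ is
$$I^0(F)\xrightarrow{d}I^1(F)\xrightarrow{d}\cdots\xrightarrow{d}I^n(F),\qquad I^p(F)=\operatorname{Ind}_P^G H_p(\mathfrak n,F).$$
By Kostant's theorem [Ko], for $F=[s_0,\dots,s_m]$ and $p\le m$,
$$I^p(F)=I\big([s_0+1,\dots,s_{p-1}+1,s_{p+1},\dots,s_m],\ p-s_p\big). \tag{1.1}$$
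There is one exception: if $p=n/2$ and $s_m>0$, then $I^p(F)$ is the direct sum of (1.1) and its dual. The other terms are given by
$$I^p(F\det)=I^p(F)\det,\qquad I^{n-p}(F\det)=I^p(F)^\vee .$$
A *summand* of $I^p(F)$ means one of these one or two principal series, with its inducing data. Define $J^q(F')$, $0\le q\le n-1$, in the same way for $G'$.

**Definition.** A pair $(I,J)$ of principal series has **type** $\tau\in\mathbb N$ if, for some $F'\subset F$ and some $p$, $I$ is a summand of $I^p(F)$ and $J$ is a summand of $J^{p+\tau}(F')$.

Most pairs have no type, and no pair has two. Let $E(X,Y)=\sum_k\dim\operatorname{Ext}^k_{G'}(X,Y)\,z^k$, with Ext defined in §3. Its constant term is $\dim\operatorname{Hom}_{G'}(X,Y)$.

**Theorem 1.** *For arbitrary $I=I(V,\lambda)$ and $J=J(W,\nu)$,*
$$E(I,J)=[V:W]+\begin{cases}1+z&\text{for type }0,\\ z^{\tau-1}(1+z)^2&\text{for type }\tau\ge1,\\ 0&\text{otherwise.}\end{cases}\tag{1.2}$$
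*In particular, $\dim\operatorname{Hom}_{G'}(I,J)$ is $[V:W]+1$ for types $0$ and $1$, and $[V:W]$ in all other cases.*

*Nonzero differential SBOs exist only for resonant pairs. For a resonant pair they form a space of dimension $[V:W]+1$ for type $1$, and $[V:W]$ in all other cases.*

*Type $0$ forces $[V:W]=1$. For type $1$, we have $[V:W]=1$ if and only if $e=1$ and $p=\lfloor (n-1)/2\rfloor$.*

**Theorem 2.** *If $[V:W]=1$, then $\widetilde{\mathbb A}_{\lambda,\nu}=0$ if and only if $(I,J)$ has type $0$. For every pair of principal series, the SBOs have a basis built from Taylor coefficients of the families $\widetilde{\mathbb A}$ and from BGG operators, as listed in §7.*

Put $\Pi_0(F)=F$, $\Pi_i(F)=dI^{i-1}(F)$ for $1\le i\le n$, and $\Pi_{n+1}(F)=F\det$. Define $\pi_j(F')$, $0\le j\le n$, likewise. These and the irreducible principal series exhaust the irreducible representations.

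Let $V_p(F)$ be the $O(n)$-module $H_p(\mathfrak n,F)$. For a representation $Y$ of $G'$, put $[Y:V]=\dim\operatorname{Hom}_{O(n)}(V,Y)$, where $O(n)$ is now the maximal compact subgroup of $H$. Thus $[J(W,\nu):V]=[V:W]$, and Lemma 4(a) gives $[\pi_j(F'):V]$ by explicit inequalities.

**Theorem 3.** *Let $\Pi$ and $\pi$ be irreducible representations of $G$ and $G'$.*

1. *Suppose $\Pi\cong\Pi_i(F)$ and $\pi\cong\pi_j(F')$ with $F'\subset F$. Then, discarding negative powers of $z$,*
$$E(\Pi,\pi)=z^{j-i}+e\cdot\begin{cases}z^{\,i+j-n-1}&n\text{ even},\\ z^{\,n-i-j}&n\text{ odd}.\end{cases}$$
*So $\operatorname{Hom}_{G'}(\Pi,\pi)\ne0$ if and only if $(\Pi,\pi)\cong(\Pi_l(F),\pi_l(F'))$ for some $l$.*

2. *For all other pairs, $\operatorname{Ext}^k_{G'}(\Pi,\pi)=0$ for $k>0$, and the multiplicity is as follows.*
   - *If $\Pi=I(V,\lambda)$, it is $[\pi:V]$.*
   - *If $\Pi=\Pi_i(F)$, where we may take $i\le(n+1)/2$, it is $1$ when $[\pi:V_{i-1}(F)]=1$ and $[\pi:V_{i-2}(F)]=0$, and it is $0$ otherwise. Here $V_p(F)=0$ for $p<0$.*

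The degree-zero part of Theorem 3(1) is the pattern of [KS18, KS19], of which we give an independent proof. The new results are the resonant case for general $V,W$ in Theorems 1 and 2, the extension of the branching law to all irreducible pairs, and the higher Ext groups. We do not treat spin covers, and we do not give coordinate formulas for the differential operators.

**Example.** Let $n=3$, $V=[a]$ and $W|_{O(2)}=[b]$ with $b\geq1$. Consider resonant pairs with $\lambda\in\mathbb Z$.

- For $b>a$, type 1 means $\lambda\le1-b$ and $|\nu-1|\le a$. This recovers the existence criterion of [PV].
- For $b<a$, a case left open in [PV], the differential SBOs form a two-dimensional space exactly when $b\le1-\lambda\le\nu-2\le a-1$.

**Method.** We extend the Bruhat analysis of [KS15, KS18] to Ext groups, following Prasad's homological view of branching [Pr] (see [WZ] for real general linear groups). Higher Ext groups vanish for non-resonant pairs. One of the spheres $S^n$, $S^{n-1}$ has odd dimension, and dualizing its BGG complex reverses the parity in the resonance condition. This gives acyclic resolutions from which everything can be computed. No earlier classification of SBOs is used.

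## 2. Preliminaries

Let $\eta$ be the nontrivial character of $G'/H$, and let $\det'$ be the determinant of the factor $H$. Thus $\det|_{G'}=\eta\det'$.

### 2.1 Principal series

We use the following known facts, and their analogues for $G'$. See [CSS] for (S1), and [Co] and [KS18, Appendix I] for (S2) and (S3).

**(S1)** The maps $d$ are equivariant differential operators, with nonzero components between all summands. They form a resolution of the constant sheaf $F$. Hence there are exact sequences
$$0\to\Pi_p(F)\to I^p(F)\to\Pi_{p+1}(F)\to0\qquad(0\le p\le n).\tag{2.1}$$

**(S2)** Each $\Pi_i(F)$ is irreducible, and $\Pi_i(F)\cong\Pi_{n+1-i}(F\det)$.

**(S3)** Call a principal series *plain* if it is not a summand of any $I^p(F)$. A plain principal series is irreducible and isomorphic to its dual. Every irreducible representation is a plain principal series or some $\Pi_i(F)$.

We omit $F,F'$ from the notation when they are fixed. Put $I_p=(I^p)^\vee$ and $J_q=(J^q)^\vee$. Applying (2.1) to $F\det$ and $F'\det'$ gives
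$$0\to\Pi_{p+1}\to I_p\to\Pi_p\to0,\qquad 0\to\pi_{q+1}\to J_q\to\pi_q\to0.\tag{2.2}$$

The *block* of $F$ consists of the $\Pi_i(F)$ and the summands of all $I^p(F)$ and $I_p(F)$. A plain principal series and its dual also form a block. Each irreducible member of a block embeds in a principal series of the block, with cokernel zero or an irreducible member. It is likewise a quotient of one.

### 2.2 Signs

For integral parameters put
$$\operatorname{sg}I(V,\lambda)=(-1)^\lambda\omega_V,\qquad \operatorname{sg}J(W,\nu)=(-1)^\nu\omega_W .$$
A pair with opposite signs is not resonant. Also
$$\operatorname{sg}I^\vee=(-1)^n\operatorname{sg}I,\qquad \operatorname{sg}J^\vee=(-1)^{n-1}\operatorname{sg}J.\tag{2.3}$$
Let $\operatorname{sg}F$ and $\operatorname{sg}F'$ be the scalars by which $-1\in O(n+2,\mathbb C)$ acts. They agree if $F'\subset F$, and twisting $F'$ by $\eta$ changes its sign. By (1.1), every $I^p(F)$ has the sign of $F$, and every $J^q(F')$ has the sign of $F'$.

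### 2.3 Compact branching

Recall that $[s]|_{O(k-1)}$ is multiplicity free. It consists of the $[t]$ with $s_0\ge t_0\ge s_1\ge t_1\ge\cdots$, together with their twists by $\det$ if $[s]$ is self-associate.

Let $\lambda_p$ and $\nu_q$ be the parameters of any summands of $I^p(F)$ and $J^q(F')$. They increase strictly with the index, so a summand determines its position in the complex. If $F'\subset F$, interlacing gives
$$\lambda_q\le\nu_q<\lambda_{q+1}\qquad(0\le q\le n-1).\tag{2.4}$$
In particular, a pair that has a type is resonant. Set $\nu_{-1}=-\infty$ and $\nu_n=+\infty$.

**Lemma 4.**

(a) *Let $F'|_H=[t_0,\dots,t_m]$, where $t_m=0$ if $n$ is even, and put $t_{-1}=\infty$. For $j\le m$, the $O(n)$-types of $\pi_j(F')$ are the $[v_0,\dots,v_{m-1}]$ with*
$$t_i<v_i\le t_{i-1}+1\quad(i<j),\qquad t_{i+1}\le v_i\le t_i\quad(i\ge j),$$
*together with their twists by $\det$ if $[t]$ is self-associate. Each occurs once.*

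(b) *If $F'\subset F$, then $[\pi_j(F'):V_p(F)]=\delta_{j,p}+e\,\delta_{j,n-p}$ for $0\le j,p\le n$.*

(c) *Let $n$ be even, and let $I=I(V,\lambda)$ with $\lambda\in\mathbb Z$ and $\operatorname{sg}I=\operatorname{sg}F'$. Then $I$ is a summand of $I^j(F)$ for some $F\supset F'$ if and only if $[\pi_j(F'):V]=1$ and $\nu_{j-1}<\lambda\le\nu_j$.*

*Proof.* (a) The case $j=0$ is the branching rule. For $j<m$, Frobenius reciprocity describes the types of $J^j$ by the displayed inequalities for $i\ne j$, together with $t_{j+1}\le v_j\le t_{j-1}+1$. Removing the types of $\pi_j$ leaves those of $\pi_{j+1}$.

(b) We show that, whenever the highest weights interlace,
$$[\pi_j(F'):V_p(F)]=[F:F']_H\,\delta_{j,p}+[F:F'{\det}']_H\,\delta_{j,n-p},$$
where $[\,\cdot:\cdot\,]_H$ denotes multiplicity over $H$. Both sides are unchanged by $(F,p)\mapsto(F\det,n-p)$, by $(F',j)\mapsto(F'\det',n-j)$, and by twisting $F$ and $F'$ simultaneously. So assume $j,p\le m$, $F'|_H=[t]$, and $F=[s]$ or $[s]\det$.

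The partition $v$ in (1.1) has $v_i>t_i$ exactly for $i<p$. It satisfies the inequalities in (a) exactly when $j=p$. If $j=p<n/2$, then $[v]\det$ occurs in $\pi_j$ exactly when $[s]$ or $[t]$ is self-associate. This is also the condition for $[t]$ to occur in $[s]\det$. If $j=p=n/2$, then $[v]$ is self-associate, and both sides equal the number of summands of $I^p(F)$.

(c) The statement is unchanged by twisting everything by $\det$, and by
$$(I,F,F',j)\mapsto(I^\vee,F\det,F'\eta{\det}',n-j).$$
So assume $j\le m$ and $F'|_H=[t]$. Then $F\supset F'$ means that $F=[s]$, that $t_i\le s_i\le t_{i-1}$ for all $i$, and that the signs agree.

By (1.1), $I$ is a summand of $I^j([s])$ exactly when $V=[v]$ and
$$s=(v_0-1,\dots,v_{j-1}-1,\ s_j,\ v_j,\dots,v_{m-1}),$$
where $s_j=j-\lambda$ if $j<m$, and $s_j=|m-\lambda|$ if $j=m$. The signs then agree by hypothesis. The interlacing inequalities for $i\neq j$ are those of (a). The one for $i=j$ is $\nu_{j-1}<\lambda\le\nu_j$. ∎

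We have $[J^q:V_p]=[\pi_q:V_p]+[\pi_{q+1}:V_p]$. By (b), this is nonzero for $q=p$, and equals $e(\delta_{2p+1,n}+\delta_{2p+2,n})$ for $q=p+1$. This proves the last paragraph of Theorem 1.

## 3. Ext groups and the Bruhat filtration

Let $K'=O(n)\times\langle r\rangle$ be the maximal compact subgroup of $G'$. Define
$$\operatorname{Ext}^k(X,Y)=H^k\big(\mathfrak g',K';\operatorname{Hom}_{\rm cont}(X,Y)\big).$$
The cochains are the continuous $K'$-maps $\Lambda^k(\mathfrak g'/\mathfrak k')\otimes X\to Y$. Thus $\operatorname{Ext}^0=\operatorname{Hom}_{G'}$, and $\operatorname{Ext}^k=0$ for $k>n$. Call $(X,Y)$ *acyclic* if $\operatorname{Ext}^k(X,Y)=0$ for all $k>0$. Write $\chi(X,Y)$ for the value of $E(X,Y)$ at $z=-1$.

A short exact sequence that splits continuously over $K'$ gives a long exact sequence, in either variable. The sequences (2.1) and (2.2) split in this way, by orthogonal projection in the compact picture. Descending induction on $k$ and the last sentences of §2.1 give the following.

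**Block principle.** *If $(X,J)$ is acyclic for all principal series $J$ in a block of $G'$, then $(X,Y)$ is acyclic for all $Y$ in that block. The same holds in the first variable. It also holds with acyclicity replaced by finite-dimensionality of all Ext groups.*

Since $\mathfrak p'/\mathfrak m'\cong\mathfrak g'/\mathfrak k'$, evaluation at $\infty$ and Frobenius reciprocity for $K'$ give an isomorphism of cochain complexes. This is Shapiro's lemma (cf. [BW, III.2]):
$$\operatorname{Ext}^k(X,J(W,\nu))=H^k\big(\mathfrak p',M';\operatorname{Hom}_{\rm cont}(X,W_\nu)\big).\tag{3.1}$$
For $X=F'$, the $\mathfrak n'$-cohomology is $\operatorname{Hom}(H_*(\mathfrak n',F'),W_\nu)$, on which $\mathfrak a$ acts semisimply. Hence
$$E(F',J)=\begin{cases}z^q(1+z)&\text{if $J$ is a summand of }J^q(F'),\\0&\text{if there is no such }q.\end{cases}\tag{3.2}$$

By (3.1), an SBO from $I$ to $J$ is a $P'$-equivariant distribution $u:I\to W_\nu$. It is differential exactly when $u$ is supported at $\infty$ [KP]. Write $\operatorname{Diff}(I,J)$ for the space of differential SBOs.

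**Proposition 5.** *Let $I=I(V,\lambda)$ and $J=J(W,\nu)$.*

(a) *All $\operatorname{Ext}^k(I,J)$ are finite-dimensional, and $\chi(I,J)=[V:W]$.*

(b) *If $(I,J)$ is not resonant, then it is acyclic and $\operatorname{Diff}(I,J)=0$.*

(c) *If $(I,J)$ is resonant, then*
$$\dim\operatorname{Hom}_{G'}(I,J)-\dim\operatorname{Diff}(I,J)=\tfrac{d}{dz}E(I,J)\big|_{z=-1}.$$

*Proof.* The sections that are flat at $\infty$ are the Schwartz functions on $\mathbb R^n$. So there is an exact sequence of $P'$-modules
$$0\to\mathcal M\to\operatorname{Hom}_{\rm cont}(I,W_\nu)\to\mathcal S'(\mathbb R^n)\otimes\operatorname{Hom}(V,W)\to0,$$
where $\mathcal M$ consists of the distributions supported at $\infty$. We compute the cohomology of the outer terms. Taking $M'$-invariants is exact, by averaging.

*The open cell.* The algebra $\mathfrak n'$ acts by $\partial_1,\dots,\partial_{n-1}$. Each $\partial_i$ is surjective on tempered distributions, with kernel those independent of $x_i$. So the $\mathfrak n'$-cohomology is $\mathcal S'(\mathbb R)\otimes\operatorname{Hom}(V,W)$, in degree $0$. On it a generator of $\mathfrak a$ acts by $x\partial_x-\mu$, where $\mu=\lambda+\nu-n$.

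This operator is surjective on $\mathcal S'(\mathbb R)$. Indeed, write a tempered distribution as $g^{(k)}$, with $g$ continuous of polynomial growth and $k$ so large that $\operatorname{Re}(\mu+k)>0$. The function
$$f(x)=|x|^{\mu+k}\int_{\operatorname{sgn}x}^x g(y)\,|y|^{-\mu-k}\,\frac{dy}{y}$$
is bounded near $0$, has polynomial growth, and satisfies $(x\partial_x-\mu-k)f=g$ as a distribution. Hence $(x\partial_x-\mu)f^{(k)}=g^{(k)}$.

The kernel is spanned by one even and one odd homogeneous distribution [GS, Ch. I, §3]. Invariance under $-1\in M'$ selects the parity $(-1)^\kappa$. So the open cell contributes a space of dimension $[V:W]$ in degree $0$, and nothing else.

*The point $\infty$.* As an $M'A$-module,
$$\mathcal M=\bigoplus_{a\geq0} S^a(\mathbb C^{n-1}\oplus\eta)\otimes\operatorname{Hom}(V,W).$$
Consider the $\mathfrak n'$-cochains of degree $k$ with values in the $a$-th piece. The dilation by $c$ acts on them by $c^{\nu-\lambda-a-k}$, and $-1\in M'$ acts by $(-1)^{a+k+\kappa}$.

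Thus $\mathfrak a$ acts semisimply, and $H^*(\mathfrak p',M';\mathcal M)$ has Poincaré polynomial $(1+z)h(z)$, where $h$ is that of $H^*(\mathfrak n',\mathcal M)^{M'A}$. In the non-resonant case there are no invariant cochains, so $h=0$. In the resonant case put $l=\nu-\lambda$. The invariant cochains form a finite-dimensional complex, and the Koszul identity
$$\sum_k(-1)^k\,\Lambda^k\mathbb C^{n-1}\otimes S^{l-k}(\mathbb C^{n-1}\oplus\eta)=\eta^l$$
gives $h(-1)=\dim(\eta^l\otimes\operatorname{Hom}(V,W))^{M'}=[V:W]$.

*Conclusion.* Let $b$ be the rank of the only connecting map that can be nonzero, the one leaving degree $0$. Then
$$E(I,J)=[V:W]+(1+z)(h(z)-b),\qquad \dim\operatorname{Hom}_{G'}-\dim\operatorname{Diff}=[V:W]-b,$$
and $b=0$ if $h=0$. All three assertions follow. ∎

By the block principle, all Ext groups below are finite-dimensional.

### The regular family

We recall the construction of [KS18]. Suppose $[V:W]=1$, and fix a nonzero $O(n-1)$-map $\operatorname{pr}:V\to W$. For $\operatorname{Re}\lambda\gg|\operatorname{Re}\nu|$, the integral
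$$u_{\lambda,\nu}(f)=\frac1{\Gamma\big(\frac{\lambda+\nu-n+1+\kappa}2\big)}\int_{\mathbb R^n}|x_n|^{\lambda+\nu-n}(\operatorname{sgn}x_n)^\kappa\operatorname{pr}f(x)\,dx\tag{3.3}$$
converges and defines an SBO $T_{\lambda,\nu}$. On $\mathbb R^n$ this distribution is entire in $(\lambda,\nu)$ and never zero.

In the coordinate $y=x/|x|^2$ near $\infty$, it is $|y|^{\lambda-\nu-n}$ times an entire family of distributions of parity $(-1)^\kappa$ on the unit sphere. Taylor expansion at $y=0$ therefore continues $T_{\lambda,\nu}$ meromorphically. Its poles are at most simple and lie on the resonant lines. The normalized family of [K17, KS18] is
$$\widetilde{\mathbb A}_{\lambda,\nu}=T_{\lambda,\nu}\big/\,\Gamma\big(\tfrac{\lambda-\nu+\kappa}2\big).$$
For non-resonant pairs, $T_{\lambda,\nu}$ spans $\operatorname{Hom}_{G'}(I,J)$ by Proposition 5.

## 4. The open orbit and the Euler characteristic

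The coordinate $x_n$ extends to a section $\xi\in I(\mathbb C,-1)$. It transforms under $G'$ by $\eta$ and vanishes simply along $S^{n-1}$.

Multiplication by $|\xi|^\lambda$ identifies the sections of $I(V,\lambda)$ that have compact support in $S^n\smallsetminus S^{n-1}=G'/O(n)$ with
$$\mathcal C_V=C_c^\infty(G'\times_{O(n)}V).$$
By (3.3),
$$T_{\lambda,\nu}|_{\mathcal C_V}=\Gamma\big(\tfrac{\lambda+\nu-n+1+\kappa}2\big)^{-1}S,\tag{4.1}$$
where $S:\mathcal C_V\to J(W,\nu)$ is nonzero and independent of $\lambda$. For irreducible $\pi$, Frobenius reciprocity gives
$$\operatorname{Hom}_{G'}(\mathcal C_V,\pi)\neq0\ \Longrightarrow\ [\pi:V]\ne0.\tag{4.2}$$
Indeed, the transpose of a nonzero map sends $\pi^\vee$ to smooth sections, which we evaluate at the base point.

**Lemma 6.** *For every irreducible $\pi$, $\chi(I(V,\lambda),\pi)=[\pi:V]$.*

*Proof.* Both sides are additive in $\pi$, and they agree on principal series. So it suffices to treat $\pi=F'$. Restriction to $S^{n-1}$ gives an exact sequence
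$$0\to I(V,\lambda+1)\otimes\eta\xrightarrow{\ \xi\ }I(V,\lambda)\to J(V|_{M'},\lambda)\to0.$$
It splits over $K'$, by averaging an extension operator. For every principal series $J$ we have $\chi(J,F')=\chi(F'^\vee,J^\vee)=0$, by (3.2). Hence $\chi(I(V,\lambda),F')$ is unchanged by $\lambda\mapsto\lambda+2$, and we may take $\operatorname{Re}\lambda$ large.

Then $I=I(V,\lambda)$ is not resonant with any principal series in the block of $F'$, so all $(I,\pi_j)$ are acyclic. Put $a_j=\dim\operatorname{Hom}_{G'}(I,\pi_j)$ and $y_j=[\pi_j:V]$. Embed $\pi_j$ in a principal series. The SBOs into that principal series form a space of dimension at most one, and by (4.1) a nonzero one is nonzero on $\mathcal C_V$. So (4.2) gives $a_j\le y_j$. But $a_0+a_1=\chi(I,J^0)=y_0+y_1$. Hence $a_0=y_0$. ∎

## 5. Proof of Theorem 1

It suffices to prove (1.2). Its derivative at $z=-1$ is $1$ for type $0$ and $0$ otherwise, so Proposition 5 then gives the statement on differential SBOs.

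Proposition 5 proves (1.2) for non-resonant pairs. If $I$ and $J$ are both plain, we may replace either by its dual so that $\operatorname{Re}\lambda\ge n/2$ and $\operatorname{Re}\nu\le(n-1)/2$. The new pair is not resonant, so (1.2) holds in this case too.

From now on $(I,J)$ is resonant, and $I$ and $J$ are not both plain. Then $\lambda,\nu\in\mathbb Z$ and $\operatorname{sg}I=\operatorname{sg}J$.

Put $Q_\tau=0$ for $\tau<0$, $Q_0=1$, and $Q_\tau=z^{\tau-1}(1+z)$ for $\tau\geq1$.

**Lemma 7.** *Suppose there is a long exact sequence, in degrees $k\geq0$,*
$$\cdots\to \mathcal A^k\to\operatorname{Ext}^k(I,J)\to \mathcal B^k\to \mathcal A^{k+1}\to\cdots.$$
*Suppose that, for some $\tau\in\mathbb Z$, the Poincaré polynomials of $\mathcal A$ and $\mathcal B$ agree in positive degrees with $z^{\tau-1}(1+z)$ and $z^\tau(1+z)$ respectively. Then $E(I,J)=[V:W]+(1+z)Q_\tau$.*

*Proof.* Let $k\ge1$. Then $\mathcal B^k\ne0$ requires $k\ge\tau$, while $\mathcal A^{k+1}\neq0$ requires $k<\tau$. So only the connecting map $\mathcal B^0\to\mathcal A^1$ can be nonzero. Let $c$ be its rank, which is zero if $\tau\le0$. This determines $E(I,J)$ in positive degrees, and $\chi(I,J)=[V:W]$ determines the constant term:
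$$E(I,J)=[V:W]+(1+z)(Q_\tau-c).$$
If $\tau\ge1$, the derivative at $-1$ is $-c$. It is nonnegative by Proposition 5(c), so $c=0$. ∎

### 5.1 The case of odd $n$

If $I$ is plain, then $I\cong I^\vee$, and $(I^\vee,J)$ is not resonant by (2.3). So (1.2) holds.

Otherwise $I=I^p(F)$, and $I$ determines $(F,p)$ because $n$ is odd. All the $I_i(F)$ have sign opposite to that of $J$, so all $(I_i,J)$ are acyclic. Dimension shifting in (2.2) gives
$$\operatorname{Ext}^k(\Pi_i,J)\cong\operatorname{Ext}^{k+i}(F,J)\qquad(k\ge1).\tag{5.1}$$

Suppose $J$ is not a summand of any $J^q(F')$ with $F'\subset F$. Then $E(F,J)=0$ by (3.2), so $(I,J)$ is acyclic by (5.1) and (2.1), as required.

Suppose $J$ is such a summand. The constituents of $F|_{G'}$ have distinct highest weights, so $E(F,J)=z^q(1+z)$. By (5.1), Lemma 7 applies with $\mathcal A=\operatorname{Ext}(\Pi_{p+1},J)$, $\mathcal B=\operatorname{Ext}(\Pi_p,J)$ and $\tau=q-p$. This proves (1.2).

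### 5.2 The case of even $n$

If $J$ is plain, then $J\cong J^\vee$, and $(I,J^\vee)$ is not resonant. So (1.2) holds.

Otherwise $J$ is a term of the BGG complex of a unique $F'$, and $\operatorname{sg}F'=\operatorname{sg}I$. Since $n$ is even, all principal series in the block of $I$ have this sign, while all $J_q(F')$ have the opposite sign. So $(X,J_q)$ is acyclic for every $X$ in the block of $I$. By (2.2),
$$\operatorname{Ext}^k(X,\pi_0)\cong\operatorname{Ext}^{k+n}(X,\pi_n)=0\qquad(k\geq1).$$

Put $J_{-1}=\pi_0$, and let $\partial_q$ be the composite $J_q\to\pi_q\hookrightarrow J_{q-1}$. Then
$$0\to\pi_j\to J_{j-1}\to\cdots\to J_0\to J_{-1}\to0$$
is an acyclic resolution. Put $C_q(X)=\operatorname{Hom}_{G'}(X,J_q)$. Then $\operatorname{Ext}^*(X,\pi_j)$ is the cohomology of
$$C_{j-1}(X)\to C_{j-2}(X)\to\cdots\to C_{-1}(X),\tag{5.2}$$
with $C_q$ in degree $j-1-q$. Each $C_q$ is exact on the sequences (2.1) of the block.

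Put $y_q=[\pi_q:V]$ and $y_{-1}=0$. By Lemma 6,
$$\dim C_q(I)=y_q+y_{q+1}\le1 .$$

**Lemma 8.** *For $0\le q\le n-1$, the map $\partial_q:C_q(I)\to C_{q-1}(I)$ is zero if $\nu_{q-1}<\lambda\le\nu_q$, and has rank $y_q$ otherwise.*

*Proof.* We may assume that both spaces are nonzero, since otherwise $y_q=0$. For $\zeta$ near $\lambda$, let $T_q(\zeta):I(V,\zeta)\to J_q$ be the operator (3.3). It is holomorphic in $\zeta$ and spans the space of SBOs.

The parameter of $J_q$ is $n-1-\nu_q$. So by (4.1),
$$T_q(\zeta)|_{\mathcal C_V}=\gamma_q(\zeta)^{-1}S_q,\qquad\gamma_q(\zeta)=\Gamma\big(\tfrac{\zeta-\nu_q+\kappa_q}2\big).$$
Here $\kappa_q\equiv\lambda-\nu_q \pmod 2$, because $\operatorname{sg}I=\operatorname{sg}F'$. Thus $\gamma_q$ has a simple pole at $\lambda$ if $\lambda\le\nu_q$, and is finite and nonzero there otherwise.

We claim that $\partial_qS_q\ne0$ if and only if $y_q=1$. If $y_q=0$, apply (4.2) to $\pi_q$. If $y_q=1$, then $y_{q+1}=0$, so by (4.2) $S_q$ does not take values in $\ker\partial_q=\pi_{q+1}$.

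Let $q\ge1$. By uniqueness, $\partial_qT_q(\zeta)=f(\zeta)\,T_{q-1}(\zeta)$ with $f$ holomorphic. Restricting to $\mathcal C_V$ gives $\partial_qS_q=c\,S_{q-1}$ for a constant $c$, and
$$f=c\,\gamma_{q-1}/\gamma_q .$$
So $f(\lambda)=0$ exactly when $y_q=0$ or $\nu_{q-1}<\lambda\le\nu_q$.

Let $q=0$, so that $y_0=1$. If $\lambda>\nu_0$, then $\partial_0T_0(\lambda)$ is nonzero on $\mathcal C_V$. If $\lambda\le\nu_0$, then $I=I^0(F)$ with $F\supset F'$, by Lemma 4(c). The restriction $C_{-1}(I)\to C_{-1}(F)$ is then a surjection of one-dimensional spaces, hence an isomorphism. Also $C_0(F)=0$, by (3.2) and the signs. Hence $\partial_0=0$ on $C_0(I)$. ∎

By Lemmas 8 and 4(c), the rank of $\partial_p$ is smaller than $y_p$ exactly when $I$ is a summand of $I^p(F)$ for some $F\supset F'$. This happens for at most one $p$. Counting dimensions in (5.2) gives
$$E(I,\pi_j)=y_j+\begin{cases}z^{j-p-1}(1+z)&\text{if there is such a }p<j,\\0&\text{otherwise.}\end{cases}$$

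Write $J=J^q(F')$. If there is no such $p$, then $(I,J)$ is acyclic, as required. Otherwise Lemma 7 applies with $\mathcal A=\operatorname{Ext}(I,\pi_q)$, $\mathcal B=\operatorname{Ext}(I,\pi_{q+1})$ and $\tau=q-p$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

**Part (1), $n$ even.** We use (5.2). Fix $-1\le q\le n-1$, and put $a_i=\dim C_q(\Pi_i)$. Then $a_0=\delta_{q,-1}$, by (3.2) and the signs. By exactness and Lemma 6,
$$a_p+a_{p+1}=[\pi_q:V_p]+[\pi_{q+1}:V_p]\qquad(\pi_{-1}=0).$$
Lemma 4(b) and induction give $a_i=\delta_{i,q+1}+e\,\delta_{i,n-q}$.

So the complex $C_\bullet(\Pi_i)$ has a one-dimensional term at $q=i-1$, another at $q=n-i$ if $e=1$, and no others. Two terms are adjacent only if $e=1$ and $i\in\{m,m+1\}$. In that case both summands of $I^m(F)$ are isomorphic to $\Pi_i$, by (2.1) and (S2). So $\partial_m=0$ by Lemmas 8 and 4(c). Thus all differentials vanish, and (5.2) gives the formula.

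**Part (1), $n$ odd.** All principal series in the block of $F'$ have the sign of $F$. The $I_p$ and $\Pi_{n+1}=F\det$ have the opposite sign. By Proposition 5 and the block principle, all $(I_p,\pi_j)$ are acyclic. By (3.2) and the block principle, $(\Pi_{n+1},\pi_j)$ is acyclic. Its Hom space vanishes as well, since $\pi_j$ embeds in a principal series of the block.

The resolution
$$0\to\Pi_{n+1}\to I_n\to\cdots\to I_i\to\Pi_i\to0$$
therefore computes $\operatorname{Ext}^*(\Pi_i,\pi_j)$. The term in degree $p-i$ is $\operatorname{Hom}_{G'}(I_p,\pi_j)$. By Lemmas 6 and 4(b), its dimension is $\delta_{p,j}+e\,\delta_{p,n-j}$.

Two nonzero terms are adjacent only if $e=1$ and $j\in\{m,m+1\}$. In that case $\pi_j$ is isomorphic to a summand of $J^m(F')$, so $E(\Pi_0,\pi_j)=z^m(1+z)$ by (3.2). The complex for $i=0$ then shows that the differential between the two terms vanishes. The formula follows.

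In both parities, the criterion for $\operatorname{Hom}_{G'}(\Pi,\pi)\neq0$ follows from the formula and (S2).

**Part (2).** No pair of principal series from the blocks of $\Pi$ and $\pi$ has a type, since otherwise we would be in case (1). By Theorem 1 and the block principle, all pairs from these two blocks are acyclic. Lemma 6 settles the case $\Pi=I(V,\lambda)$.

For the $\Pi_i(F)$, put $a_i=\dim\operatorname{Hom}_{G'}(\Pi_i,\pi)$ and $b_p=[\pi:V_p]$. Then $a_p+a_{p+1}=b_p$. Also $a_0=0$, since $\pi\not\subset F$. Embed $\pi$ in some $J(W,\nu)$, and let $w$ and $s$ be the partitions of $W$ and $F$. For $p<n/2$ we then have $b_p\le1$.

If $b_p=b_{p'}=1$ with $p<p'<n/2$, then $p'=p+1$. Otherwise, interlacing of $w$ with the two partitions (1.1) would give $s_{p+1}+1\le w_p\le s_{p+1}$.

Since the $a_i$ are nonnegative, the recursion now determines them for $i\le(n+1)/2$. We get $a_i=1$ if $i-1$ is the first index $p$ with $b_p=1$, and $a_i=0$ otherwise. This is the stated criterion. ∎

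## 7. Proof of Theorem 2

### Zeros

Let $[V:W]=1$. At non-resonant parameters $\widetilde{\mathbb A}_{\lambda,\nu}\ne0$. Fix a resonant point $(\lambda,\nu_0)$ and expand
$$u_{\lambda,\nu}=\frac{R}{\nu-\nu_0}+u^0+O(\nu-\nu_0).$$
The residue $R$ is supported at $\infty$, and $\widetilde{\mathbb A}_{\lambda,\nu_0}$ corresponds to a nonzero constant times $R$. We show that $R=0$ if and only if a non-differential SBO exists.

If $R=0$, then $u^0$ is equivariant and nonzero on $\mathbb R^n$. It defines a non-differential SBO, which is a multiple of $\partial_\nu\widetilde{\mathbb A}_{\lambda,\nu}|_{\nu=\nu_0}$.

Conversely, suppose a non-differential SBO exists. By the computation on the open cell, after scaling its distribution is $u^0+v$ with $v\in\mathcal M$. Let $L$ be the generator of the dilations, acting on $\operatorname{Hom}_{\rm cont}(I,W_{\nu_0})$. The equation $(L+\nu-\nu_0)u_{\lambda,\nu}=0$ gives $LR=0$ and $Lu^0=-R$. Hence $Lv=R$ and $L^2v=0$. Since $L$ is semisimple on $\mathcal M$, we get $R=0$.

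By Theorem 1, a resonant pair admits a non-differential SBO exactly when it has type $0$. This proves the assertion about zeros.

### Bases

By Theorem 1, the following four cases cover all nonzero spaces of SBOs.

**(i) $[V:W]=1$, and the pair has neither type $0$ nor type $1$.** The space is spanned by $\widetilde{\mathbb A}_{\lambda,\nu}$. If the pair is resonant, this residue is the differential SBO, unique up to a scalar.

**(ii) Type $0$.** For small $\zeta\ne0$, the operator $\widetilde{\mathbb A}_{\lambda+\zeta,\nu+\zeta}$ is nonzero and differential, by (i). Its first nonzero Taylor coefficient $D$ at $\zeta=0$ is therefore a differential SBO from $I$ to $J$. A basis is $\{D,\ \partial_\nu\widetilde{\mathbb A}_{\lambda,\nu}\}$.

**(iii) Type $1$ and $[V:W]=0$.** Here $I$ is a summand of $I^p(F)$ and $J$ is a summand of $J^{p+1}(F')$. Choose a summand $I(V',\lambda')$ of $I^{p+1}(F)$. Let $D:I(V',\lambda')\to J$ be the differential operator from (ii), extended by zero to $I^{p+1}(F)$. We claim that $D\circ d|_I$ is nonzero, so that it spans the space.

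On $\mathbb R^n$, $D$ has constant coefficients and is homogeneous of order $\nu-\lambda'$. Choose a $V'$-valued polynomial $f$ of that degree with $Df\ne0$. By (2.4), each component of the next BGG operator is homogeneous of order $\lambda_{p+2}-\lambda'>\nu-\lambda'$. Hence $df=0$, and by (S1) $f$ is locally in the image of $d$. So $D$ is nonzero on $\Pi_{p+1}$. By (S1) and (S2) we have $\Pi_{p+1}=d(I)$, which proves the claim.

**(iv) Type $1$ and $[V:W]=1$.** If $n$ is even, $I^{p+1}(F)$ has two irreducible summands. A component of $d$ maps $I$ onto either of them, say $I'$. Composition with it embeds $\operatorname{Hom}_{G'}(I',J)$ in $\operatorname{Hom}_{G'}(I,J)$.

If $n$ is odd, $J^p(F')$ has two irreducible summands, and $d$ embeds either of them, say $J'$, in $J$. Composition with it embeds $\operatorname{Hom}_{G'}(I,J')$ in $\operatorname{Hom}_{G'}(I,J)$.

In both cases the auxiliary pair has type $0$, so both spaces are two-dimensional. The basis from (ii) therefore maps to a basis. ∎
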